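\documentclass[reqno,oneside,11pt]{amsart}
\usepackage{amssymb}
\addtocounter{section}{-1}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem*{ThmA}{Theorem A}
\newtheorem*{ThmAp}{Theorem A'}
\newtheorem*{CorB}{Corollary B}
\newtheorem*{CorC}{Corollary C}
\newtheorem*{ConjD}{Conjecture D}
\theoremstyle{definition}
\newtheorem{Example}[Thm]{Example}
\newtheorem{Def}[Thm]{Definition}

\newcommand{\C}{\mathbf{C}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Qb}{\overline{\mathbf{Q}}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\PP}[1]{\mathbf{P}^{#1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\wU}{\widetilde{\mathcal{U}}}
\newcommand{\Hol}{\mathrm{Hol}}
\newcommand{\Gr}{\mathrm{Gr}}
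\newcommand{\reg}{\mathrm{reg}}
\newcommand{\vol}{\operatorname{Vol}}
\newcommand{\hh}{\hat h}
\newcommand{\e}{\varepsilon}
\newcommand{\vp}{\varphi}

\begin{document}

\title[Manin--Mumford and Bogomolov in large degree]
{The dynamical Manin--Mumford and Bogomolov conjectures for most maps of large degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For $k\ge2$ and large $d$ we construct an open set of holomorphic maps of
$\PP{k}$ of degree $d$, with volume tending to $1$, on which the dynamical
Manin--Mumford conjecture holds for subvarieties of every dimension and
degree. For the maps in this set with algebraic coefficients we prove the
dynamical Bogomolov conjecture, with a lower bound for heights that is
optimal up to a constant.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Brolin~\cite{Br} discovered that the preimages of a point under a polynomial
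have a limiting distribution which, with at most one exception, does not
depend on the point. For a holomorphic map $f:\PP{k}\to\PP{k}$ of degree
$d\ge2$ with Green current $T$, and a hypersurface $H$, the analogous
statement reads
\begin{equation}\label{brolin}
  \frac{1}{d^n\deg H}f^{n*}[H]\to T\quad\text{as $n\to\infty$}.
\end{equation}
Favre and Jonsson~\cite{FJ} showed for $k=2$ that every obstruction
to~\eqref{brolin} comes from a totally invariant algebraic set. This was
extended to all $k$ by Dinh and Sibony~\cite{DS}, and recently to all
codimensions by Liu, Yang and You~\cite{LYY}.

These theorems describe the full preimage. When $f$ has algebraic
coefficients one can ask for much more: the equidistribution of a single
Galois orbit of preimages, or of preperiodic points, or of any subvarieties
whose canonical height $\hh$ tends to zero. By a theorem of Yuan~\cite{Yu},
the obstructions are now the subvarieties of height zero, and the problem is
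to identify them. Zhang's \emph{dynamical Bogomolov conjecture}
\cite{Zh1,Zh4} predicts that they are preperiodic. The \emph{dynamical
Manin--Mumford conjecture}, which makes sense for any complex map, predicts
the same for subvarieties in which preperiodic points are Zariski dense.

We prove both conjectures for most maps of large degree. Subvarieties are
always closed and irreducible. If $\dim V\ge1$, we write $g(V)$ for the
geometric genus of a general linear section of $V$ of dimension one. The
space $\Hol_d$ of holomorphic maps of $\PP{k}$ of degree $d$ is Zariski open
in a projective space, and $\vol$ denotes its Fubini--Study probability
measure (see Section~\ref{background}).

\begin{ThmA}
  Let $k\ge2$. For every sufficiently large $d$ there is an open set
  $\cU_d\subset\Hol_d$, satisfying
  \begin{equation}\label{most}
    \vol(\Hol_d\setminus\cU_d)=O(d^{-q})\quad\text{for every $q>0$},
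  \end{equation}
  with the following property. If $f\in\cU_d$ is defined over $\Qb$, then
  there is $c=c(f)>0$ such that
  \begin{equation}\label{bound}
    \hh(V)\ \ge\ \frac{c}{1+g(V)/\deg V}\ \ge\ \frac{c}{\deg V}
  \end{equation}
  for every subvariety $V\subset\PP{k}$ over $\Qb$ that has positive
  dimension and is not preperiodic.
\end{ThmA}

The first inequality is sharp, up to the value of $c$, in each dimension
$1\le\dim V<k$; see Example~\ref{sharp}. The maps defined over $\Q(i)$ are
already dense in $\cU_d$.

A first consequence is Zhang's equidistribution conjecture~\cite{Zh4} for
these maps. To a subvariety $V$ of dimension $r$ we attach the probability
measure $\mu_V=T^r\wedge[V]/\deg V$.

\begin{CorB}
  Let $f\in\cU_d$ be defined over a number field $K$, and let $V_n$ be points
  or subvarieties over $\Qb$ with $\hh(V_n)\to0$. Assume that no proper
  preperiodic subvariety contains $V_n$ for infinitely many $n$. Then the
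  averages of $\mu_{V_n}$ over the Galois conjugates of $V_n$ over $K$
  converge to $T^k$.
\end{CorB}

For a hypersurface $H$, the number $m(H)=k\,\hh(H)\deg H$ is the dynamical
analogue of the logarithmic Mahler measure. Theorem~A gives the Lehmer-type
bound $m(H)\ge kc$, and this yields Brolin's theorem for individual
components.

\begin{CorC}
  Let $f\in\cU_d$ and the irreducible hypersurface $H$ be defined over $\Qb$,
  and assume that $H$ is not preperiodic. Then $f^{-n}H$ has at most
  $m(H)/(kc)$ irreducible components for every $n$. If~\eqref{brolin} holds,
  then $[H_n]/\deg H_n\to T$ for any choice of irreducible components $H_n$
  of $f^{-n}H$.
\end{CorC}

The Manin--Mumford statement needs no assumption on the coefficients.

\begin{ThmAp}
  For every $f\in\cU_d$ the following hold:
  \begin{itemize}
  \item[(1)] a subvariety of $\PP{k}$ containing a Zariski dense set of
    preperiodic points is preperiodic;
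  \item[(2)] only finitely many subvarieties of positive dimension are
    periodic.
  \end{itemize}
\end{ThmAp}

These results do not settle the conjectures in general. The degree must be
large in terms of $k$, the set $\cU_d$ is open only in the Euclidean
topology, and the constant $c$ is not effective. We expect the following.

\begin{ConjD}
  For all $k,d\ge2$, the bound~\eqref{bound} holds for every map defined over
  $\Qb$ in some nonempty Zariski open subset of $\Hol_d$.
\end{ConjD}

The models for the two conjectures are the theorems of Raynaud~\cite{Ra},
Ullmo~\cite{Ul} and Zhang~\cite{Zh2,Zh3} on abelian varieties and tori. For
arbitrary polarized endomorphisms the conclusion has to be amended, because
of examples with complex multiplication~\cite{GTZ}. Outside the setting of
groups there are results for split maps of $(\PP{1})^k$~\cite{GNY}, for lifts
of Frobenius~\cite{Xi}, and for regular polynomial maps of $\C^2$ under a
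condition at infinity~\cite{DFR}. Fakhruddin~\cite{Fa2} proved the
Manin--Mumford conjecture for generic maps of $\PP{k}$, whose coefficients
are algebraically independent. Such maps fill no open set, and none of them
is defined over $\Qb$.

The closest recent work is that of Gauthier and Taflin~\cite{GT}. They show
that the maps of $\PP{2}$ with a special curve of bounded degree are not
Zariski dense, and they obtain uniform bounds for subvarieties of bounded
degree under general regular polynomial maps. Lower bounds
like~\eqref{bound}, with logarithmic losses, were proved for tori by Amoroso
and David~\cite{AD} and, under a hypothesis on ordinary primes, for abelian
varieties by Galateau~\cite{Ga}.

As in~\cite{Ul,Zh3}, we reach a contradiction by showing that two measures,
which arithmetic equidistribution forces to be close, are in fact far apart.
Without a group law a different way to separate them is needed. We show that
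\emph{the dimension of $V$ can be read from $\mu_V$}. For $f\in\cU_d$ there
is a single smooth function $\vp$ such that $\int\vp\,d\mu_V$ is close to
$\dim V$, for all $V$ whose genus is at most linear in the degree.

Two facts combine to give this. First, such a $V$ has bounded curvature on
average, so it looks linear at the scale $d^{-1/2}$ on which a typical map of
degree $d$ oscillates. Second, let $F$ be a Gaussian polynomial lift of $f$.
Along a linear subspace of dimension $r$, the measure $(f^*\omega)^r$ gives
$\|F\|^2$ approximately the Gamma distribution of parameter $k+1-r$, and this
distribution determines $r$. The restriction on the genus costs nothing,
because every subvariety satisfies it after finitely many iterations.
Counting these iterations gives~\eqref{bound}.

The principle that a linear bound on the genus forces local flatness comes
from the theory of laminar and woven currents of Dujardin~\cite{Du},
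de~Th\'elin~\cite{dT} and Dinh~\cite{Di}. Ji and Xie~\cite{JX} combined it
with arithmetic equidistribution to study small curves in one-parameter
families. The decorrelation of Gaussian polynomials beyond the scale
$d^{-1/2}$ is classical; see~\cite{BSZ}. We prove directly the forms of these
two facts that we use.

Section~\ref{background} recalls what we need on heights and states the
analytic theorem to which everything reduces. Section~\ref{genus} relates the
genus to iteration and to curvature, and Section~\ref{segments} estimates
integrals of oscillating forms over subvarieties. We define $\cU_d$ in
Section~\ref{openset} and estimate its volume in Section~\ref{volume}.
Theorem~A and its corollaries are proved in Section~\ref{proofmain}, and
Theorem~A' in Section~\ref{complex}.

\section{Background and Reduction}\label{background}

The dimension $k\ge2$ is fixed. In Sections~\ref{genus}--\ref{volume}, the
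letter $C$ denotes positive constants depending only on $k$. Let
$\omega=dd^c\log\|Z\|$ be the Fubini--Study form on $\PP{k}$, normalized to
have mass one.

Let $\cP_d$ be the space of tuples $F=(F_0,\dots,F_k)$ of homogeneous
polynomials of degree $d$ on $\C^{k+1}$. We give it the unitarily invariant
Hermitian product for which the monomials $(d!/\alpha!)^{1/2}Z^\alpha$, placed
in the various components, form an orthonormal basis. This product defines
the measure $\vol$ on $\Hol_d\subset\mathbf{P}(\cP_d)$. Equivalently, $\vol$
is the law of $[F]$ when $F$ is a standard complex Gaussian vector in $\cP_d$.

If $F$ is a lift of $f\in\Hol_d$, we put
\begin{equation*}
  N([Z])=\frac{\|F(Z)\|^2}{\|Z\|^{2d}},\qquad u=\frac{1}{2d}\log N,\qquad
  \beta=\frac1df^*\omega=\omega+dd^cu.
\end{equation*}
The Green current $T=\lim d^{-n}f^{n*}\omega$ is then
\begin{equation}\label{green}
  T=\beta+dd^cw,\qquad w=\sum_{n\ge1}d^{-n}u\circ f^n.
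\end{equation}
It has continuous potentials, so the measures $\mu_V$ are well defined.

We regard $\Qb$ as a subfield of $\C$. Suppose that $f$ is defined over a
number field $K$, and let $\overline{L}$ be $\mathcal{O}(1)$ with its
canonical adelic metric. A subvariety $V$ over $\Qb$ of dimension $r$ has
canonical height
\begin{equation*}
  \hh(V)=\frac{\overline{L}^{\,r+1}\cdot V}{(r+1)\deg V},
\end{equation*}
where intersection numbers are normalized to be independent of the base
field. A point has height zero exactly when it is preperiodic. Let $e(V)$ be
the infimum of the $a>0$ for which the points of height at most $a$ are
Zariski dense in $V$.

\begin{Prop}[\cite{Zh1}]\label{zhang}
  We have $\hh(fV)=d\,\hh(V)$ and
  \begin{equation*}
    0\le\hh(V)\le e(V)\le(r+1)\hh(V).
  \end{equation*}
\end{Prop}

A sequence of subvarieties $V_i\subset W$ is \emph{generic in $W$} if each
proper Zariski closed subset of $W$ contains $V_i$ for only finitely many
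$i$. If in addition $\hh(V_i)\to0$, then $e(V_i)\to0$, so $e(W)=0$ and
$\hh(W)=0$. No subvariety has smaller height than such a $W$, so Yuan's
equidistribution theorem for small subvarieties takes the following form.
Earlier versions are in~\cite{Au,BI}.

\begin{Thm}[{\cite[Section~3]{Yu}}]\label{yuan}
  Let $W$ be a subvariety defined over $K$, and let $(V_i)$ be a generic
  sequence in $W$ with $\hh(V_i)\to0$. Then the averages of
  $\mu_{\sigma V_i}$ over $\sigma\in\mathrm{Gal}(\Qb/K)$ converge weakly to
  $\mu_W$.
\end{Thm}

We shall apply this to the following class of subvarieties.

\begin{Def}
  For a subvariety $V\subset\PP{k}$ of dimension $r\ge1$, set
  \begin{equation*}
    \kappa(V)=\frac{2g(V)-2}{\deg V}-(r-1).
  \end{equation*}
  We call $V$ \emph{tame} if $r\ge1$ and $\kappa(V)\le1$.
\end{Def}

Tameness does not involve $f$, and it is preserved by automorphisms of the
field $\C$. Tame subvarieties may be singular and of arbitrarily large degree.

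\begin{Thm}\label{key}
  There is a real function $\theta\in C_c^\infty((0,\infty))$ and, for all
  large $d$, an open set $\wU_d\subset\cP_d$ of lifts of holomorphic maps,
  such that:
  \begin{itemize}
  \item[(i)] if $F\in\wU_d$ and $\vp=\theta\circ N$, then every tame
    subvariety $V$ satisfies
    \begin{equation}\label{dimension}
      \Bigl|\int\vp\,d\mu_V-\dim V\Bigr|\le\frac13;
    \end{equation}
  \item[(ii)] the Gaussian measure of $\cP_d\setminus\wU_d$ is $O(d^{-q})$
    for every $q>0$.
  \end{itemize}
\end{Thm}

We take $\cU_d$ to be the image of $\wU_d$ in $\Hol_d$. It is open and
satisfies~\eqref{most}. By~\eqref{dimension}, the convergence in
Theorem~\ref{yuan} is impossible when the $V_i$ and $W$ are tame and
$\dim V_i<\dim W$. This is the contradiction behind Theorem~A. The next four
sections prove Theorem~\ref{key}, and they use no arithmetic.

\section{Genus and curvature}\label{genus}

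Let $V$ have dimension $r\ge1$, let $p:Y\to V$ be a projective resolution of
singularities, and put $L=p^*\mathcal{O}(1)$. By Bertini's theorem, $r-1$
general hyperplanes cut out on $Y$ a smooth irreducible curve of genus $g(V)$.
The adjunction formula therefore gives
\begin{equation}\label{slope}
  \kappa(V)=\frac{K_Y\cdot L^{r-1}}{L^r}.
\end{equation}

\begin{Lemma}\label{decay}
  For $f\in\Hol_d$ we have $\kappa(fV)\le\kappa(V)/d$. In particular:
  \begin{itemize}
  \item[(i)] the image of a tame subvariety is tame;
  \item[(ii)] $f^nV$ is tame as soon as $d^n\ge2g(V)/\deg V$;
  \item[(iii)] periodic subvarieties of positive dimension are tame.
  \end{itemize}
\end{Lemma}

\begin{proof}
  Since $f$ is finite, $fV$ has dimension $r$. Choose resolutions $Y$ of $V$
  and $Y'$ of $fV$ such that $f$ lifts to a generically finite morphism
  $\pi:Y\to Y'$. If $L'$ is the hyperplane class on $Y'$, then $\pi^*L'=dL$.
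  The divisor $K_Y-\pi^*K_{Y'}$ is effective and $L$ is nef, so
  \begin{equation*}
    \kappa(fV)=\frac{\pi^*K_{Y'}\cdot(dL)^{r-1}}{(dL)^r}
    \le\frac{K_Y\cdot(dL)^{r-1}}{(dL)^r}=\frac{\kappa(V)}{d}.
  \end{equation*}
  This gives (i) and (ii). If $f^nV=V$ with $n\ge1$, it gives $\kappa(V)\le0$.
\end{proof}

Let $\Gr$ be the Grassmannian of $r$-dimensional linear subspaces of $\PP{k}$,
and let $\omega_{\Gr}$ be the Fubini--Study form of its Pl\"ucker embedding.
The Gauss map $\gamma:V_\reg\to\Gr$ sends a point to the embedded tangent
space of $V$ there.

\begin{Lemma}\label{gauss}
  If $V$ is tame, then
  \begin{equation*}
    \int_{V_\reg}\gamma^*\omega_{\Gr}\wedge\omega^{r-1}\le(r+2)\deg V.
  \end{equation*}
\end{Lemma}

\begin{proof}
  In local coordinates on $Y$, lift $p$ to a holomorphic map $\tilde p$ with
  values in $\C^{k+1}\setminus\{0\}$, and set
  \begin{equation*}
    J=\tilde p\wedge\partial_1\tilde p\wedge\dots\wedge\partial_r\tilde p.
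  \end{equation*}
  Multiplying $\tilde p$ by a function multiplies $J$ by its $(r+1)$-th
  power. Changing coordinates multiplies $J$ by the Jacobian determinant.
  So the components of $J$ are global sections of $K_Y+(r+1)L$, not all zero,
  and they are the Pl\"ucker coordinates of $\gamma\circ p$.

  Hence $dd^c\log\|J\|$ is a positive closed current in the class of
  $K_Y+(r+1)L$. It equals $(\gamma\circ p)^*\omega_{\Gr}$ on a Zariski open
  set. Integrating it against $p^*\omega^{r-1}$ and using~\eqref{slope}, we
  bound the integral in the lemma by $(\kappa(V)+r+1)\deg V$.
\end{proof}

\section{Averages along segments}\label{segments}

We show here that a form with small averages along short straight segments
has small integral over every tame subvariety.

Fix $1\le r\le k$. Let $G_r$ be the compact complex manifold of pairs $(x,P)$,
where $x\in\PP{k}$ and $P\subset T_x\PP{k}$ is a complex $r$-plane. Take a
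standard affine chart of $\PP{k}$, and split its coordinates, in some order,
as $z=(z',z'')\in\C^r\times\C^{k-r}$. The planes that are graphs over $\C^r$
have the form $\{(v,Mv)\}$ for a matrix $M$, so $(z,M)$ is a chart of $G_r$.
There are finitely many such charts, and the \emph{boxes}
\begin{equation*}
  \Omega=\{|z_j|<2,\ |M_{ij}|<2\}
\end{equation*}
cover $G_r$. Indeed, given $(x,P)$, choose a homogeneous coordinate of $x$ of
largest modulus, and then a Pl\"ucker coordinate of $P$ of largest modulus.
When $r=k$ there is no matrix $M$, and the terms below that differentiate it
are absent.

Let $\alpha$ be a smooth $2r$-form on $\PP{k}$, and let $dm$ be the Lebesgue
volume form in the variables $z'$. In each chart, write the restriction of
$\alpha(z)$ to the graph of $M$ as $\Phi(z,M)\,dm$. For $0<\rho\le1$ set
\begin{equation*}
  v_M=(e_1,Me_1),\qquad
  \Phi_\rho(z,M)=\frac1\rho\int_0^\rho\Phi(z+sv_M,M)\,ds,
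\end{equation*}
where $e_1$ is the first basis vector of $\C^r$. Let $[\alpha]_\rho$ be the
maximum of $|\Phi_\rho|$ over the closures of all the boxes.

\begin{Prop}\label{average}
  If $V$ is tame of dimension $r$, then
  \begin{equation*}
    \frac{1}{\deg V}\Bigl|\int_V\alpha\Bigr|\le
    C\bigl([\alpha]_\rho+\rho\|\alpha\|_{C^0}+\rho^2\|\alpha\|_{C^1}\bigr).
  \end{equation*}
\end{Prop}

\begin{proof}
  Let $\widehat V\subset G_r$ be the closure of
  $\{(x,T_xV):x\in V_\reg\}$. It is a subvariety of dimension $r$, so
  integration over it is a closed current. The part above the singular locus
  of $V$ has measure zero. Fix, independently of $V$, a smooth partition of
  unity on $G_r$ subordinate to the boxes. It suffices to estimate
  $\int_{\widehat V}\psi\Phi\,dm$, where $\psi$ is a member of the partition,
  with compact support in a box $\Omega$.

  Let $X$ denote differentiation in the variable $z$ along the real vector
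  $v_M$, and define
  \begin{equation*}
    \Psi(z,M)=\int_0^\rho\Bigl(1-\frac s\rho\Bigr)\Phi(z+sv_M,M)\,ds.
  \end{equation*}
  Integration by parts in $s$ gives $X\Psi=\Phi_\rho-\Phi$. For
  $(z,M)\in\Omega$ the points $z+sv_M$ stay in a fixed compact subset of
  $\C^k$. Moreover, the derivative of $\Phi(z+sv_M,M)$ with respect to $M$ is
  at most $C(\|\alpha\|_{C^0}+s\|\alpha\|_{C^1})$. Hence
  \begin{equation}\label{corrector}
    |\Psi|+|D_M\Psi|\le C\bigl(\rho\|\alpha\|_{C^0}+\rho^2\|\alpha\|_{C^1}\bigr)
    \quad\text{on $\Omega$}.
  \end{equation}

  Near a regular point whose lift lies in $\Omega$, the variety $V$ is a
  graph $z''=h(z')$, and $M=Dh(z')$ on $\widehat V$. Put
  $t=\operatorname{Re}z'_1$, so that $\partial_t(z',h(z'))=v_M$. The form
  $\psi\Psi\,\iota_{\partial_t}dm$ is smooth on $G_r$, and its differential
  restricts on $\widehat V$ to
  \begin{equation*}
    \bigl(X(\psi\Psi)+D_M(\psi\Psi)\cdot\partial_tDh\bigr)\,dm.
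  \end{equation*}
  This has integral zero. Therefore
  \begin{equation}\label{stokes}
    \int_{\widehat V}\psi\Phi\,dm=\int_{\widehat V}
    \bigl(\psi\Phi_\rho+\Psi X\psi+D_M(\psi\Psi)\cdot\partial_tDh\bigr)\,dm.
  \end{equation}

  In affine coordinates on $\Gr$, the Gauss map is $z'\mapsto(M,z''-Mz')$,
  and these coordinates are bounded on $\Omega$. On $\widehat V\cap\Omega$ we
  thus have $\sum i\,dM_{ab}\wedge d\overline{M}_{ab}\le C\gamma^*\omega_{\Gr}$
  and $\sum i\,dz'_a\wedge d\bar z'_a\le C\omega$. It follows that
  \begin{equation*}
    (1+|D^2h|^2)\,dm\le
    C\bigl(\omega^r+\gamma^*\omega_{\Gr}\wedge\omega^{r-1}\bigr).
  \end{equation*}
  Lemma~\ref{gauss} now gives
  $\int_{\widehat V\cap\Omega}(1+|\partial_tDh|)\,dm\le C\deg V$. We conclude
  by inserting this bound and~\eqref{corrector} into~\eqref{stokes}.
\end{proof}

\section{The open set $\mathcal{U}_d$}\label{openset}

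The functions $t^{k-r}e^{-t}$, $1\le r\le k$, are linearly independent. We
can therefore fix a real $\theta\in C_c^\infty((0,\infty))$, depending only on
$k$, such that
\begin{equation}\label{moments}
  \frac{1}{(k-r)!}\int_0^\infty\theta(t)\,t^{k-r}e^{-t}\,dt=r
  \qquad\text{for $1\le r\le k$}.
\end{equation}
Given a lift $F$ of a holomorphic map, put
\begin{equation*}
  \vp=\theta\circ N,\qquad\alpha_r=\vp\,\beta^r-r\,\omega^r.
\end{equation*}
From now on $\e=1/(30k)$ and $\rho=d^{-1/3}$.

\begin{Def}
  The set $\wU_d$ consists of the $F\in\cP_d$ such that
  \begin{itemize}
  \item[(U1)] $N>e^{-\sqrt d}$ on $\PP{k}$;
  \item[(U2)] $\|N\|_{C^j}<d^{j/2+\e}$ for $0\le j\le3$;
  \item[(U3)] $[\alpha_r]_\rho<1/\log d$ for $1\le r\le k$.
  \end{itemize}
\end{Def}

These conditions are open, and (U1) implies that $F$ defines a holomorphic map.

\begin{Lemma}\label{norms}
  Condition \textup{(U2)} implies
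  \begin{equation*}
    \|\vp\|_{C^2}\le Cd^{13/12},\qquad\|\alpha_r\|_{C^0}\le Cd^{1/12},\qquad
    \|\alpha_r\|_{C^1}\le Cd^{7/12}.
  \end{equation*}
\end{Lemma}

\begin{proof}
  On the support of $\vp$, the function $N$ is bounded below by a positive
  constant depending only on $\theta$. By the chain rule, the derivatives of
  order $j=1,2,3$ of $\vp$ and of $\log N$ are $O(d^{j/2+j\e})$ there. Since
  $\beta=\omega+(2d)^{-1}dd^c\log N$, we get $|\beta|\le Cd^{2\e}$ and
  $|D\beta|\le Cd^{1/2+3\e}$ on this support. Hence
  $\|\alpha_r\|_{C^0}\le Cd^{2k\e}$ and
  $\|\alpha_r\|_{C^1}\le Cd^{1/2+(2k+1)\e}$. Finally $(2k+1)\e\le1/12$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{key}\textup{(i)}]
  Let $F\in\wU_d$ and let $V$ be tame of dimension $r$. By (U1) and (U2) we
  have $|\log N|\le\sqrt d$, so the function $w$ in~\eqref{green} satisfies
  $|w|\le d^{-3/2}$. Integration by parts gives
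  \begin{equation*}
    \int_V\vp\,(T^r-\beta^r)
    =\sum_{j=0}^{r-1}\int_Vw\,dd^c\vp\wedge T^j\wedge\beta^{r-1-j}.
  \end{equation*}
  Each current $T^j\wedge\beta^{r-1-j}\wedge[V]$ is positive and has mass
  $\deg V$. By Lemma~\ref{norms}, the sum is at most
  $Cd^{-3/2}d^{13/12}\deg V=Cd^{-5/12}\deg V$ in absolute value.

  On the other hand, $\int_V\vp\,\beta^r=r\deg V+\int_V\alpha_r$. We estimate
  the last integral by Proposition~\ref{average}, using (U3) and
  Lemma~\ref{norms}. Altogether,
  \begin{equation*}
    \Bigl|\int\vp\,d\mu_V-r\Bigr|\le
    C\Bigl(d^{-5/12}+\frac{1}{\log d}+d^{-1/4}+d^{-1/12}\Bigr).
  \end{equation*}
  This is at most $1/3$ once $d$ is large in terms of $k$.
\end{proof}

\section{Volume estimates in $\mathrm{Hol}_d$}\label{volume}

In this section we prove Theorem~\ref{key}(ii). Let $F$ be a standard complex
Gaussian vector in $\cP_d$, so that
\begin{equation}\label{kernel}
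  \E\bigl(F_i(Z)\overline{F_j(Z')}\bigr)=\delta_{ij}\langle Z,Z'\rangle^d.
\end{equation}
Almost surely $F$ defines a holomorphic map. We call an event
\emph{negligible} if its probability is $O(d^{-q})$ for every $q$, with
constants depending only on $k$ and $q$.

\subsection{The distribution at one point}

Let $(x,P)\in G_r$. Choose orthonormal vectors $a_0,\dots,a_r$ in $\C^{k+1}$
such that $x=[a_0]$ and $P$ is spanned by the images of $a_1,\dots,a_r$. Put
\begin{equation}\label{jet}
  \xi=F(a_0),\qquad\zeta_l=d^{-1/2}\,\partial_{a_l}F(a_0)\quad(1\le l\le r).
\end{equation}
Differentiating~\eqref{kernel} shows that $\xi,\zeta_1,\dots,\zeta_r$ are
independent standard Gaussian vectors in $\C^{k+1}$. In particular
$N(x)=\|\xi\|^2$ has density $t^ke^{-t}/k!$.

\begin{Lemma}\label{mean}
  Write $\alpha_r|_P=R\,\omega^r|_P$. Then $R$ is a function of
  $(\xi,\zeta_1,\dots,\zeta_r)$ that does not depend on $d$, $x$ or $P$. It
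  has mean zero and finite moments of all orders.
\end{Lemma}

\begin{proof}
  Let $\zeta_l^\perp$ be the orthogonal projection of $\zeta_l$ to
  $\xi^\perp\simeq\C^k$. In the basis $a_1,\dots,a_r$ of $P$, the matrix of
  $\beta$ relative to $\omega$ is
  $\|\xi\|^{-2}\langle\zeta_j^\perp,\zeta_l^\perp\rangle$. Hence
  \begin{equation*}
    R=\theta(\|\xi\|^2)\,\|\xi\|^{-2r}
    \det\bigl(\langle\zeta_j^\perp,\zeta_l^\perp\rangle\bigr)-r.
  \end{equation*}
  The moments are finite because $\theta(t)t^{-r}$ is bounded. Conditionally
  on $\xi$, the $\zeta_l^\perp$ are independent standard Gaussian vectors in
  $\C^k$. By Gram--Schmidt, their Gram determinant has mean
  $k(k-1)\cdots(k-r+1)$. Thus
  \begin{equation*}
    \E R=\frac{k!}{(k-r)!}\int_0^\infty\theta(t)\,t^{-r}\,
    \frac{t^ke^{-t}}{k!}\,dt-r,
  \end{equation*}
  which vanishes by~\eqref{moments}.
\end{proof}

\subsection{Bounds for $N$}

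\begin{Lemma}\label{size}
  The failure of \textup{(U1)} or \textup{(U2)} is negligible.
\end{Lemma}

\begin{proof}
  Let $N_*=\max N$. After a unitary change of coordinates, a given point is
  $[1:0:\dots:0]$, and near it $N=\|F(1,z)\|^2(1+\|z\|^2)^{-d}$. On the ball
  $\|z\|\le d^{-1/2}$ we have $\|F(1,z)\|^2\le eN_*$. By Cauchy's estimates,
  the derivatives of order $j\le3$ of $F(1,z)$ at $0$ are at most
  $Cd^{j/2}N_*^{1/2}$. Those of $(1+\|z\|^2)^{-d}$ are at most $Cd^{j/2}$.
  Therefore
  \begin{equation}\label{cauchy}
    \|N\|_{C^j}\le Cd^{j/2}N_*\quad(j\le3),\qquad
    \mathrm{Lip}(\sqrt N)\le C\sqrt{dN_*}.
  \end{equation}

  By the case $j=1$, there is a set of at most $Cd^k$ points, independent of
  $F$, on which the maximum of $N$ is at least $N_*/2$. Each $N(x)$ has an
  exponential tail, so the event $N_*>d^{\e/2}$ is negligible. Outside this
  event, \eqref{cauchy} gives (U2) for large $d$.

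  Suppose that $N_*\le d^{\e/2}$ and that (U1) fails, and put
  $\delta=e^{-\sqrt d/2}$. By~\eqref{cauchy}, the set $\{N\le4\delta^2\}$
  contains a ball of radius $\delta/(Cd)$, so its volume is at least
  $C^{-1}(\delta/d)^{2k}$. The expected volume of this set is at most
  $C\delta^{2k+2}$. By Markov's inequality, the event we are considering has
  probability at most $Cd^{2k}\delta^2$.
\end{proof}

\subsection{A uniform law of large numbers}

\begin{Lemma}\label{lln}
  The failure of \textup{(U3)} is negligible.
\end{Lemma}

\begin{proof}
  Fix $r$ and a chart of $G_r$, and let $\Phi$ be the function attached to
  $\alpha_r$ in Section~\ref{segments}. Put $n=\lfloor d^{1/12}\rfloor$ and
  $\tau=\rho/n\ge d^{-5/12}$, and define
  \begin{equation*}
    \cA(z,M)=\frac1n\sum_{j=0}^{n-1}\Phi(z+j\tau v_M,M).
  \end{equation*}
  Then $\Phi_\rho(z,M)$ is the mean of $\cA(z+sv_M,M)$ over $0\le s\le\tau$.
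  So it suffices to show that, outside a negligible event, $|\cA|<1/\log d$
  on the compact set $\Omega'=\{|z_j|\le4,\ |M_{ij}|\le2\}$.

  First fix $(z,M)\in\Omega'$. Apply Lemma~\ref{mean} at the points
  $x_j=z+j\tau v_M$, with the planes given by $M$. We get
  $\cA(z,M)=n^{-1}\sum b_jR_j$, where the $b_j$ are deterministic numbers with
  $|b_j|\le C$, and $R_j$ is the function $R$ of the vectors~\eqref{jet} at
  $x_j$.

  We claim that these vectors are nearly independent. The points $x_j$ are at
  mutual distance at least $\tau/C$. If $a_0$ and $a_0'$ are unit lifts of two
  of them, then by~\eqref{kernel} the covariances between the coordinates
  of~\eqref{jet} at these two points are at most
  \begin{equation*}
    d\,|\langle a_0,a_0'\rangle|^{d-2}\le d\exp(-d^{1/6}/C).
  \end{equation*}
  All the coordinates together thus form a complex Gaussian vector of
  dimension $\ell=n(r+1)(k+1)$ whose covariance matrix lies between
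  $(1-\delta)I$ and $(1+\delta)I$, where $\delta=\exp(-d^{1/7})$ and $d$ is
  large. Its density and the standard Gaussian density are both at least
  \begin{equation*}
    \pi^{-\ell}(1+\delta)^{-\ell}\exp\bigl(-\|y\|^2/(1-\delta)\bigr).
  \end{equation*}
  This function has integral $((1-\delta)/(1+\delta))^\ell\ge1-2\ell\delta$.
  So the two laws give any event probabilities that differ by at most
  $2\ell\delta$.

  Under the standard law the $R_j$ are independent, with mean zero and the
  distribution of $R$. For an integer $q\ge1$, expanding the power gives
  $\E(\sum b_jR_j)^{2q}\le C_qn^q$, because only the terms in which every
  index is repeated contribute. Here $C_q$ depends only on $k$ and $q$. Hence
  \begin{equation*}
    \mathrm{Prob}\Bigl(|\cA(z,M)|>\frac{1}{2\log d}\Bigr)
    \le C_q(2\log d)^{2q}n^{-q}+2\ell\delta.
  \end{equation*}
  As $q$ is arbitrary, this event is negligible, uniformly in $(z,M)$.

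  Now take a $d^{-2}$-dense subset of $\Omega'$ with at most $d^C$ points.
  Outside a negligible event, (U2) holds and $|\cA|\le1/(2\log d)$ at all
  these points. By Lemma~\ref{norms}, the function $\cA$ is then
  $Cd$-Lipschitz on $\Omega'$. So $|\cA|<1/\log d$ on $\Omega'$ for large $d$.
\end{proof}

Lemmas~\ref{size} and~\ref{lln} complete the proof of Theorem~\ref{key}.

\section{Proof of the main results}\label{proofmain}

The next lemma is used for both Theorem~A and Theorem~A'.

\begin{Lemma}\label{extract}
  Let $f\in\Hol_d$ and let $(V_i)$ be a sequence of distinct tame
  subvarieties. After passing to a subsequence and replacing each $V_i$ by
  $f^nV_i$ for one fixed $n$, the $V_i$ have a common dimension $r$ and form a
  generic sequence in a tame subvariety $W$ with $\dim W>r$.
\end{Lemma}

\begin{proof}
  We may assume that the dimension $r$ is constant. Let $W$ be minimal among
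  the Zariski closed sets that contain infinitely many $V_i$, and discard the
  other terms. By minimality, $W$ is irreducible and the sequence is generic
  in $W$. Since the $V_i$ are distinct, $\dim W>r$. By Lemma~\ref{decay},
  $f^nW$ is tame for some $n$, and all the $f^nV_i$ are tame. The finite map
  $f^n$ preserves dimensions, and the $f^nV_i$ are generic in $f^nW$.
\end{proof}

\begin{Prop}\label{gap}
  Let $f\in\cU_d$ be defined over $\Qb$. There is $a>0$ such that only
  finitely many tame subvarieties over $\Qb$ have height at most $a$.
\end{Prop}

\begin{proof}
  Otherwise there are distinct tame subvarieties $V_i$ with $\hh(V_i)\to0$.
  Apply Lemma~\ref{extract}. The heights are multiplied by a fixed power of
  $d$, so they still tend to zero. The variety $W$ is the Zariski closure of
  $\bigcup V_i$, so it is defined over $\Qb$. Choose a number field $K$ over
  which $f$ and $W$ are defined, and a lift $F\in\wU_d$ of $f$.

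  Every Galois conjugate of $V_i$ is tame of dimension $r$. By
  Theorem~\ref{yuan} and~\eqref{dimension}, we get
  $\int\vp\,d\mu_W\le r+1/3$. But $W$ is tame of dimension at least $r+1$, so
  \eqref{dimension} also gives $\int\vp\,d\mu_W\ge r+2/3$. This is a
  contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~A]
  The estimate~\eqref{most} is Theorem~\ref{key}(ii). By
  Proposition~\ref{gap}, the tame subvarieties of height zero form a finite
  set. This set is mapped into itself by $f$, so its members are preperiodic.
  Using Proposition~\ref{gap} again, we find $c_0>0$ such that every tame
  subvariety that is not preperiodic has height at least $c_0$.

  Let $V$ be any non-preperiodic subvariety of positive dimension, and write
  $g=g(V)$ and $D=\deg V$. Let $n\ge0$ be the least integer with
  $d^n\ge2g/D$, so that $d^n\le2d(1+g/D)$. By Lemma~\ref{decay} the subvariety
  $f^nV$ is tame, and it is not preperiodic. Hence
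  \begin{equation*}
    \hh(V)=d^{-n}\hh(f^nV)\ge\frac{c_0}{2d\,(1+g/D)}.
  \end{equation*}
  This is the first inequality in~\eqref{bound}, with $c=c_0/(2d)$. The
  second follows from $g\le(D-1)(D-2)/2$.
\end{proof}

\begin{proof}[Proof of Corollary~B]
  By Theorem~\ref{yuan}, it is enough to show that $(V_n)$ is generic in
  $\PP{k}$. If it is not, then a subsequence is generic in a proper
  subvariety $W$, and $\hh(W)=0$. If $W$ is a point, it is preperiodic.
  Otherwise it is preperiodic by Theorem~A. Either case contradicts the
  assumption.
\end{proof}

\begin{proof}[Proof of Corollary~C]
  A component $H'$ of $f^{-n}H$ satisfies $f^nH'=H$. So it is not
  preperiodic, and $\hh(H')=d^{-n}\hh(H)$. Theorem~A gives
  \begin{equation}\label{large}
    \deg H'\ge c\,d^n/\hh(H).
  \end{equation}
  The degrees of the components, counted with multiplicity, add up to
  $d^n\deg H$. So the divisor $f^{n*}H$ has at most $m(H)/(kc)$ components,
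  counted with multiplicity.

  This number of components is nondecreasing in $n$, so it is constant from
  some $n_0$ on. Let $H^1,\dots,H^l$ be the components of $f^{-n_0}H$. For
  $n\ge0$ the divisors $f^{n*}H^j$ are then reduced and irreducible, and they
  are the components of $f^{-n-n_0}H$. It remains to prove~\eqref{brolin} for
  each $H^j$.

  Write $[H]/\deg H=T+dd^cv$ and $[H^j]/\deg H^j=T+dd^cv_j$, with
  $v,v_j\le0$. Recall that~\eqref{brolin} is equivalent to
  $d^{-n}v\circ f^n\to0$ in $L^1$; see~\cite{FJ,DS}. We have
  $d^{-n_0}v\circ f^{n_0}=\sum b_jv_j+b$ with constants $b_j>0$ and $b$.
  Therefore
  \begin{equation*}
    0\ge b_j\,d^{-n}v_j\circ f^n\ge d^{-n-n_0}v\circ f^{n+n_0}-d^{-n}b.
  \end{equation*}
  The right-hand side tends to zero in $L^1$, and the result follows.
\end{proof}

\section{The proof of Theorem~A' and sharpness}\label{complex}

\subsection{Transcendental coefficients}

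We spread $f$ out into an algebraic family and use equidistribution on the
total space, in the spirit of Moriwaki~\cite{Mo}. Since $\wU_d$ is open, the
estimate~\eqref{dimension} holds for all nearby parameters.

Let $\Lambda$ be a smooth affine variety of dimension $e\ge1$, geometrically
irreducible over a number field $K$. Let $(f_\lambda)_{\lambda\in\Lambda}$ be
an algebraic family in $\Hol_d$, and let $t:\Lambda\to\mathbf{G}_m^e$ be an
\'etale morphism, both defined over $K$. Let $\nu$ be the pull-back by $t$ of
Haar measure on the unit torus, normalized to have mass one. It gives no mass
to proper algebraic subsets of $\Lambda(\C)$. We call an algebraic point
$(\lambda,x)$ of $\Lambda\times\PP{k}$ \emph{special} if $t(\lambda)$ is a
torsion point and $x$ is preperiodic for $f_\lambda$.

We need two results of Yuan and Zhang~\cite{YZ}.
\begin{itemize}
\item[(a)] There is a nef adelic line bundle $\overline{L}_f$ on
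  $\Lambda\times\PP{k}$ whose height at $(\lambda,x)$ is the canonical height
  of $x$ for $f_\lambda$. Its curvature $\widehat T$ has continuous potentials
  and restricts to the Green current $T_\lambda$ on each fiber
  \cite[Theorem~6.1.1]{YZ}.
\item[(b)] Let $\overline{M}$ be a nef adelic line bundle on an integral
  quasi-projective $K$-scheme $\cV$, and assume that the measure
  $c_1(\overline{M})^{\dim\cV}$ on $\cV(\C)$ is not zero. Then this measure
  is finite, and the Galois orbits of any generic sequence of points of
  height zero converge to its normalization
  \cite[Theorems~5.3.3 and~5.4.3, Lemma~5.4.4]{YZ}.
\end{itemize}

\begin{Lemma}\label{family}
  Let $\cV\subset\Lambda\times\PP{k}$ be closed, irreducible over $K$, and
  dominant over $\Lambda$ with general fibers of dimension $r$. The Galois
  orbits of any generic sequence of special points of $\cV$ converge to
  \begin{equation*}
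    \mu_{\cV}=\int\frac{T_\lambda^r\wedge[\cV_\lambda]}{\deg\cV_\lambda}
    \,d\nu(\lambda).
  \end{equation*}
\end{Lemma}

\begin{proof}
  Let $\overline{H}$ be the pull-back by $t$ of the nef adelic line bundle on
  $(\PP{1})^e$ that defines the sum of the Weil heights. Its curvature is
  $\Theta=\sum dd^c\log^+|t_j|$. Thus $\Theta^{e+1}=0$, and $\Theta^e$ is a
  positive multiple of $\nu$. By slicing,
  $\widehat T^r\wedge\Theta^e\wedge[\cV]$ is a positive multiple of $\mu_{\cV}$.

  For every integer $a\ge1$, special points have height zero for
  $\overline{L}_f+a\overline{H}$. By (b), their Galois orbits converge to the
  normalization of $(\widehat T+a\Theta)^{r+e}\wedge[\cV]$. This normalized
  measure is therefore independent of $a$. Letting $a\to\infty$ shows that it
  equals $\mu_{\cV}$.
\end{proof}

\begin{Prop}\label{finite}
  If $f\in\cU_d$, then only finitely many tame subvarieties contain a Zariski
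  dense set of preperiodic points.
\end{Prop}

\begin{proof}
  Suppose not. Lemma~\ref{extract} gives tame subvarieties $V_i$ of dimension
  $r$, each with dense preperiodic points, that are generic in a tame $W$
  with $\dim W>r$. Fix a lift $F\in\wU_d$ of $f$, and a finitely generated
  field $K_0\subset\C$ over which $F$ and $W$ are defined. Preperiodic points
  are algebraic over $K_0$, so each $V_i$ is defined over $\overline{K_0}$.
  If $K_0$ is a number field, the $V_i$ have height zero, which contradicts
  Proposition~\ref{gap}.

  Otherwise $K_0$ is the function field of a variety $\Lambda$ over a number
  field $K$ as above. The inclusion $K_0\subset\C$ is a point
  $\lambda_0\in\Lambda(\C)$. After shrinking $\Lambda$, the tuple $F$ extends
  to a family of lifts $F_\lambda$ of holomorphic maps, and there is an
  \'etale morphism $t:\Lambda\to\mathbf{G}_m^e$. Choose an open neighborhood
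  $B$ of $\lambda_0$ in $\Lambda(\C)$ on which $F_\lambda\in\wU_d$. The set
  $t(B)$ is open, so after multiplying the coordinates of $t$ by positive
  rational numbers it meets the unit torus. Then $\nu(B)>0$. Pick a
  continuous $\chi\ge0$ with compact support in $B$ and $\int\chi\,d\nu=1$,
  and define
  \begin{equation*}
    \Xi(\lambda,x)=\chi(\lambda)\,\theta(N_\lambda(x)),
  \end{equation*}
  where $N_\lambda$ is the function $N$ for $F_\lambda$.

  Let $\cV_i$ and $\cW$ be the Zariski closures over $K$ of
  $\{\lambda_0\}\times V_i$ and $\{\lambda_0\}\times W$. The sequence
  $(\cV_i)$ is generic in $\cW$. For $\nu$-almost every $\lambda$, evaluation
  at $\lambda$ embeds $K_0$ in $\C$. The components of $\cV_{i,\lambda}$ and
  $\cW_\lambda$ are then conjugates of $V_i$ and $W$ under field embeddings,
  so they are tame of the same dimensions. By~\eqref{dimension},
  \begin{equation}\label{apart}
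    \int\Xi\,d\mu_{\cV_i}\le r+\frac13,\qquad
    \int\Xi\,d\mu_{\cW}\ge r+\frac23.
  \end{equation}

  Each preperiodic point of $V_i$ spreads out to a closed subset of $\cV_i$
  that is generically finite and surjective over $\Lambda$ and consists of
  preperiodic points. Torsion points are dense in $\mathbf{G}_m^e$, so special
  points are dense in $\cV_i$.

  Enumerate the proper closed subsets of $\cW$ defined over $K$ as
  $Y_1,Y_2,\dots$. For each $n$, choose $i$ with
  $\cV_i\not\subset Y_1\cup\dots\cup Y_n$. By Lemma~\ref{family}
  and~\eqref{apart}, there is a special point
  $y_n\in\cV_i\setminus(Y_1\cup\dots\cup Y_n)$ such that the mean of $\Xi$
  over its Galois orbit is less than $r+1/2$. The sequence $(y_n)$ is generic
  in $\cW$. Lemma~\ref{family} then gives $\int\Xi\,d\mu_{\cW}\le r+1/2$,
  which contradicts~\eqref{apart}.
\end{proof}

\begin{proof}[Proof of Theorem~A']
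  Let $V$ contain a dense set of preperiodic points. We may assume
  $\dim V\ge1$. All the $f^nV$ contain dense sets of preperiodic points, and
  they are tame for large $n$ by Lemma~\ref{decay}. By
  Proposition~\ref{finite} two of them coincide, which proves (1).

  A periodic subvariety of positive dimension is tame by Lemma~\ref{decay}.
  Its periodic points are Zariski dense, as is the case for any polarized
  endomorphism~\cite[Theorem~5.1]{Fa1}. So (2) also follows from
  Proposition~\ref{finite}.
\end{proof}

\subsection{Sharpness}

The preimages that occur in Brolin's theorem show that~\eqref{bound} cannot
be improved.

\begin{Example}\label{sharp}
  Let $f\in\cU_d$ be defined over $\Qb$, and let $1\le r<k$. Consider the
  $r$-planes given by linear equations whose coefficients are roots of unity.
  They have bounded height and are Zariski dense in the Grassmannian. They
  are tame, so only finitely many of them are preperiodic.

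  For each $n$, Bertini's theorem lets us choose such a plane $\Pi_n$, not
  preperiodic, for which $V_n=f^{-n}\Pi_n$ is a smooth irreducible complete
  intersection of $k-r$ hypersurfaces of degree $d^n$. Then
  \begin{equation*}
    \kappa(V_n)=(k-r)d^n-k-1,\qquad\hh(V_n)=d^{-n}\hh(\Pi_n).
  \end{equation*}
  So $\hh(V_n)\to0$ while $\hh(V_n)(1+g(V_n)/\deg V_n)$ stays bounded. When
  $r=k-1$ we have $\deg V_n=d^n$, so the bound $c/\deg V$ is sharp for
  hypersurfaces as well.
\end{Example}

\end{document}
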